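\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\remark}{\medskip\noindent{\bf Remark. }}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{The Size of Polynomial Siegel Disks in Every Degree.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f(z)=z+a_2z^2+\dots+a_dz^d$, let $\alpha$ be irrational with approximants $p_n/q_n$, and let $r(\alpha,f)$ be the conformal radius of the Siegel disk of $e^{2\pi i\alpha}f$ at $0$. In degree two, $-\log r$ stays within a bounded distance of the Brjuno sum $B(\alpha)$. In higher degree this is known to fail. We prove that in every degree, uniformly in $\alpha$ and locally uniformly in $f$,
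$$-\log r(\alpha,f)=\sum_{n\ge0}\frac1{q_n}\max_{1\le k<d}\frac{\log^+\big(q_{n+1}\,\delta_k(p_n/q_n,f)\big)}{k}+O(1).$$
Here $\delta_k(p/q,f)$ is the distance, truncated at $1$, from $f$ to the polynomials $g$ such that $e^{2\pi ip/q}g$ has more than $k$ cycles of petals at $0$. It follows that Yoccoz's conjecture, the boundedness of $\alpha\mapsto B(\alpha)+\log r(\alpha,f)$, is true for almost every $f$. For $d\ge3$, the exceptions form a set of Hausdorff codimension exactly two.
\end{abstract}

\section{Introduction.}

Fix $d\ge2$. We denote by $\F$ the set of polynomials
$$f(z)=z+a_2z^2+\dots+a_dz^d,\qquad a_d\neq0,$$
seen as an open subset of $\C^{d-1}$ with the Euclidean distance. The polynomials of degree $d$ with an indifferent fixed point at $0$ are the maps $P_{\alpha,f}=e^{2\pi i\alpha}f$ with $\alpha$ real and $f\in\F$. For $\alpha$ irrational, $r(\alpha,f)$ is the conformal radius at $0$ of the Siegel disk of $P_{\alpha,f}$, and $r(\alpha,f)=0$ if there is no such disk. We write $p_n/q_n$ for the approximants of $\alpha$ (see appendix~\ref{app}) and
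$$B(\alpha)=\sum_{n\ge0}\frac{\log q_{n+1}}{q_n}.$$

After the work of Siegel \cite{Si}, Brjuno \cite{Br} showed that $r(\alpha,f)>0$ when $B(\alpha)<\infty$. Yoccoz \cite{Y} obtained the lower bound $\log r\ge-B(\alpha)-C$ and conjectured that it is sharp for quadratic polynomials. Buff and Ch\'eritat proved this in \cite{BC1}. So in degree two the size of the Siegel disk is known up to a bounded factor.

In \cite{BC2} they extended this estimate to some special families, and showed that it is false for $f(z)=z+z^d$ when $d\ge3$. For general polynomials they conjectured an upper bound in which $B(\alpha)$ is replaced by $B(\alpha)/(d-1)$. When $\alpha$ is fixed, potential theory gives information on most $f$ (see \cite{PM,BC2}), but the exceptional set depends on $\alpha$. For cubic polynomials and $\alpha$ of bounded type, Ch\'eritat \cite{Ch} related $-\log r$ to the distribution of the degenerate parabolic parameters with rotation number $p_n/q_n$.

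The qualitative question has recently been settled. Using a reduction of Buff, Ch\'eritat and Roesch \cite{BCR}, Dudko, Luo and Zhang \cite{DLZ} proved Douady's conjecture for polynomials: $r(\alpha,f)=0$ whenever $B(\alpha)=\infty$. Their estimates concern polynomials of Zakeri type, and give the contribution of each approximant up to a multiplicative constant. Rational maps and meromorphic maps of finite type are treated in \cite{R}.

These results leave open the quantitative question: how large is the Siegel disk of a given polynomial? The ratio between $e^{-B(\alpha)/(d-1)}$ and $e^{-B(\alpha)}$ is unbounded, and no function of $\alpha$ alone gives the answer. We answer the question up to a bounded factor.

Let $p/q$ be a rational number in lowest terms. Then
$$P_{p/q,f}^{\circ q}(z)=z+Az^{\nu q+1}+O(z^{\nu q+2}),\qquad A\ne0,$$
where $\nu=\nu(p/q,f)$ is the number of cycles of attracting petals. Each of these cycles attracts a critical point, so $1\le\nu\le d-1$ (see \cite[\S10]{M}).

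\begin{definition}
For $0\le k\le d-1$, let $\Sigma_k(p/q)$ be the closed subset of $\F$ on which $\nu(p/q,\cdot)>k$, and set
$$\delta_k(p/q,f)=\min\big\{1,\ \mathrm{dist}(f,\Sigma_k(p/q))\big\}.$$
The set $\Sigma_{d-1}(p/q)$ is empty, so that $\delta_{d-1}=1$. For $\alpha$ irrational, set
$$\Lambda_n=\max_{1\le k\le d-1}\frac1k\log^+\big(q_{n+1}\,\delta_k(p_n/q_n,f)\big)
\qquad\text{and}\qquad B(\alpha,f)=\sum_{n\ge0}\frac{\Lambda_n}{q_n}.$$
\end{definition}

\begin{theorem}\label{main}
For every compact set $K\subset\F$ there is a constant $C$ such that, for all $f\in K$ and all irrational $\alpha$,
$$e^{-C}\,e^{-B(\alpha,f)}\le r(\alpha,f)\le e^{C}\,e^{-B(\alpha,f)}.$$
\end{theorem}

\remark We have $B(\alpha)/(d-1)\le B(\alpha,f)\le B(\alpha)$. For $d=2$, theorem~\ref{main} is thus the theorem of Yoccoz and Buff--Ch\'eritat, and for $B(\alpha)=\infty$ it is that of \cite{DLZ}. Neither is used in the proof. What is new is that the two bounds match for each polynomial of degree $d\ge3$.
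\medskip

The theorem tells us which polynomials behave like the quadratic one. Let $\mathcal E$ be the set of $f\in\F$ for which $\alpha\mapsto B(\alpha)+\log r(\alpha,f)$ is unbounded on the set of Brjuno numbers $\{B(\alpha)<\infty\}$.

\begin{corollary}\label{criterion}
A polynomial $f$ lies outside $\mathcal E$ if and only if the sums
$$\sum_{n\ge0}\frac1{q_n}\min\Big\{\log q_{n+1},\ \log\frac1{\delta_1(p_n/q_n,f)}\Big\}$$
are bounded as $\alpha$ ranges over the Brjuno numbers.
\end{corollary}

\begin{theorem}\label{typical}
For $d\ge3$, the set $\mathcal E\subset\C^{d-1}$ has Hausdorff dimension $2d-4$. In particular, for almost every $f\in\F$ there is a constant $C(f)$ such that
$$|B(\alpha)+\log r(\alpha,f)|\le C(f)\quad\text{for all Brjuno numbers }\alpha.$$
\end{theorem}

The proof follows the conformal radius of the set of points which have not escaped after a given time. Finite-time orbit domains are also used in \cite{R}. From \cite{BC1} we take the relative Schwarz lemma, and the idea of setting apart the approximants for which $q_{n+1}$ exceeds a power of $q_n$. Section~\ref{surgery} is a quantitative form of the surgery of Douady--Hubbard \cite{DH} and Shishikura \cite{Sh}.

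\section{Sketch of the proof.}

In this section we deduce theorem~\ref{main} from five propositions, which are proved in sections \ref{rotations} to~\ref{lower}. We fix $K$, we take $f\in K$ and $\alpha$ irrational, and we write $P=P_{\alpha,f}$ and $\lambda=e^{2\pi i\alpha}$. The letters $C$ and $c$ stand for positive constants which depend only on $d$ and $K$ and may change from line to line. We write $D_s=\{|z|<s\}$ and $\D=D_1$.

\step1 Choose $R\ge10d$ such that $|f(z)|\ge4|z|$ for $f\in K$ and $|z|\ge R/2$.

\begin{definition}
For an integer $T\ge0$, let $U_T$ be the component of $P^{-T}(D_R)$ containing $0$. It is simply connected by the maximum principle. Let $\phi_T:(\D,0)\to(U_T,0)$ be the Riemann map with $r_T=\phi_T'(0)>0$, and set
$$\psi_T=\phi_T^{-1},\qquad \ell(T)=-\log r_T,\qquad F_T=\psi_T\circ P\circ\phi_T:\psi_T(U_{T+1})\to\D.$$
\end{definition}

The domains $U_T$ decrease, so $\ell$ is nondecreasing. If $F_T^{\circ N}$ is defined on $D_s$, then $\phi_T(D_s)\subset U_{T+N}$. Hence
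\begin{equation}\label{stay}
F_T^{\circ N}\text{ is defined on }D_s\quad\Longrightarrow\quad \ell(T+N)-\ell(T)\le\log(1/s).
\end{equation}

\begin{proposition}\label{almost}
We have $|\ell(1)|\le C$ and $r_T\to r(\alpha,f)$. For $T\ge1$, we have $\ell(2T)-\ell(T)\le C$. Moreover, there is a constant $C_0$ such that, if $0<x<1$ and $Tx^2\ge C_0$, then $F_T$ is defined for $|w|\le1-x$ and satisfies there
$$|F_T(w)-\lambda w|\le\frac{C}{Tx}\,|w|.$$
\end{proposition}

\step2 Next we locate the times at which $\ell$ can grow. Let $\kappa\ge10$ be a large integer, depending only on $d$ and $K$, to be chosen in sections \ref{upper} and~\ref{lower}. Set $Q_n=\kappa q_n$.

\begin{definition}[Resonant approximants]
An index $n\ge0$ is resonant if $q_{n+1}\ge Q_n^{20}$. Let $n_1<n_2<\cdots$ be the resonant indices. For $i\ge1$, set
$$S_i=Q_{n_i}^{10},\qquad T_i=\big\lfloor q_{n_i+1}/Q_{n_i}^{10}\big\rfloor,\qquad \omega_i=q_{n_i}^{-1/12}.$$
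Set also $T_0=\omega_0=1$. If there are only $I\ge0$ resonant indices, set $S_{I+1}=\infty$ and $\ell(\infty)=-\log r(\alpha,f)$.
\end{definition}

We have $T_0<S_1\le T_1<S_2\le T_2<\cdots$ and $\sum\omega_i\le C$. Outside the intervals $[S_i,T_i]$, the function $\ell$ is almost constant.

\begin{proposition}\label{gaps}
For $i\ge0$, we have $\ell(S_{i+1})-\ell(T_i)\le C\omega_i^2$.
\end{proposition}

\step3 If $f$ is close to $\Sigma_k(p_n/q_n)$, then $P^{\circ q_n}$ is close to the identity to a high order, and orbits drift slowly. This bounds the growth of $\ell$ on $[S_i,T_i]$.

\begin{proposition}\label{upperloss}
For $i\ge1$ and $n=n_i$, we have
$$\ell(T_i)-\ell(S_i)\le\frac{\Lambda_n}{q_n}+C\,\frac{\log Q_n}{q_n}.$$
\end{proposition}

\step4 For the converse, we must produce a point of $\Sigma_k(p/q)$ near $f$. It is enough to do so by a perturbation which is only defined on $U_N$.

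\begin{proposition}[Key inequality]\label{key}
Let $N\ge1$, let $1\le k\le d-1$ and let $p/q$ be rational. Let $h$ be holomorphic on $U_N$, with
$$h(0)=0,\qquad (P+h)'(0)=e^{2\pi ip/q},\qquad (P+h)^{\circ q}(z)=z+O(z^{kq+2}).$$
Then
$$\delta_k(p/q,f)\le Cq\,e^{CN}\sup_{U_N}|h|.$$
\end{proposition}

\step5 On $U_{T_i}$, the map $P$ is very close to a map of order $q_{n_i}$. We expand their difference in powers of $\psi_N$, truncate the series and apply the key inequality. This gives the following estimate.

\begin{proposition}\label{lowerloss}
Let $i\ge1$, $n=n_i$, $1\le N\le S_i$ and $\eta=\ell(S_i)-\ell(N)$. Then
$$\ell(T_i)-\ell(S_i)\ge\frac{\Lambda_n}{q_n}-C\Big(\eta+\sqrt\eta+\frac1{\sqrt{q_n}}+\frac{N+\log Q_n}{q_n}\Big).$$
\end{proposition}

We apply it with $N=T_{i-1}$. Proposition~\ref{gaps} gives $\eta\le C\omega_{i-1}^2$. We also have $N/q_{n_i}\le\omega_{i-1}$: this is clear for $i=1$, and for $i\ge2$ it follows from $q_{n_{i-1}+1}\le q_{n_i}$. Together with proposition~\ref{upperloss}, this yields
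$$\Big|\ell(T_i)-\ell(S_i)-\frac{\Lambda_{n_i}}{q_{n_i}}\Big|\le C\omega_{i-1}.$$
Now write
$$-\log r(\alpha,f)=\ell(1)+\sum_{i\ge0}\big(\ell(S_{i+1})-\ell(T_i)\big)+\sum_{i\ge1}\big(\ell(T_i)-\ell(S_i)\big),$$
where both series have nonnegative terms. The term $\ell(1)$ and the first series are bounded. The second series is $\sum_i\Lambda_{n_i}/q_{n_i}$ up to a bounded error. Finally, the indices which are not resonant contribute at most $\sum_n20(\log Q_n)/q_n\le C$ to $B(\alpha,f)$. Theorem~\ref{main} follows.

\section{Almost rotations.}\label{rotations}

We prove proposition~\ref{almost}. A Siegel disk at $0$ lies in every $U_T$, so $r(\alpha,f)\le\lim r_T$. If this limit is positive, a subsequence of $(\phi_T)$ converges to a univalent map with derivative $\lim r_T$ at $0$. Its image is a connected open subset of the filled Julia set. It therefore lies in the Fatou component of $0$, which is a Siegel disk. Thus $r_T\to r(\alpha,f)$.

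On $\D$ we have $|P(z)|\le|z|(1+C|z|)$, hence $1/|P(z)|\ge1/|z|-C$. So $U_T$ contains the disk of radius $1/(1+CT)$, and
\begin{equation}\label{crude}
-\log R\le\ell(T)\le\log(1+CT).
\end{equation}
Set $\eps_T=\ell(T+1)-\ell(T)$.

\begin{lemma}\label{concave}
The sequence $(\eps_T)$ is nonincreasing.
\end{lemma}

\proof The relative Schwarz lemma of \cite{BC1} says the following. Let $g:X\to Y$ be a holomorphic map between hyperbolic Riemann surfaces, let $Y'\subset Y$ be open and let $X'=g^{-1}(Y')$. Then the Poincar\'e metrics satisfy $g^*\rho_Y/\rho_X\le g^*\rho_{Y'}/\rho_{X'}$ on $X'$.

Take $g=P$, $X=Y'=U_{T+1}$ and $Y=U_T$. The component of $X'$ containing $0$ is $U_{T+2}$. At $0$, the inequality reads $r_{T+1}/r_T\le r_{T+2}/r_{T+1}$. \qed

\begin{lemma}\label{pick}
If $0<x<1$ and $\eps_T\le x^2/8$, then $F_T$ is defined for $|z|\le1-x$, and $|F_T(z)-\lambda z|\le16\eps_T|z|/x$ there.
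\end{lemma}

\proof We have $F_T=b\circ a^{-1}$, where $a=\psi_T\circ\phi_{T+1}$ and $b=\psi_T\circ P\circ\phi_{T+1}$ are self-maps of $\D$ fixing $0$. By the Schwarz lemma, $1-a(w)/w$ and $1-b(w)/(\lambda w)$ have nonnegative real part. Both are equal to $1-e^{-\eps_T}$ at $0$, so their moduli are at most $2\eps_T/(1-|w|)$. For $|w|\le1-x/2$, we get
$$\max\big\{|a(w)-w|,\ |b(w)-\lambda w|\big\}\le\frac{4\eps_T}{x}|w|\le\frac x2|w|.$$
By Rouch\'e's theorem, each $z$ with $|z|\le1-x$ is equal to $a(w)$ for some $w$ with $|w|<1-x/2$. Then $|w|\le2|z|$, and the lemma follows from $|F_T(z)-\lambda z|\le|b(w)-\lambda w|+|w-a(w)|$. \qed

It remains to show that $\eps_T\le C/T$. Indeed, $\ell(2T)-\ell(T)\le T\eps_T$ by lemma~\ref{concave}, and the estimate on $F_T$ is then given by lemma~\ref{pick}.

By lemma~\ref{concave} and (\ref{crude}), we have $\eps_T\le C\log(2T)/T$. So $\eps_T\le1/32$ for $T\ge T_*$, where $T_*$ is a constant. For these $T$, lemma~\ref{pick} with $x=1/2$ and the Schwarz lemma give $|F_T(w)|\le|w|(1+64\eps_T|w|)$ on $D_{1/2}$. Hence $1/|F_T(w)|\ge1/|w|-64\eps_T$, and $F_T^{\circ T}$ is defined on the disk of radius $1/(2+64T\eps_T)$. Put $y_T=T\eps_T$. By lemma~\ref{concave} and (\ref{stay}),
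$$y_{2T}\le2\big(\ell(2T)-\ell(T)\big)\le2\log(2+64y_T).$$
It follows that $y_T\le\max\{20,y_{T_*}\}$ for $T=2^jT_*$, $j\ge0$. Since $(\eps_T)$ is monotone, $y_T\le C$ for all $T\ge1$. \qed

\section{Between two resonances.}

Proposition~\ref{gaps} rests on one step of the classical averaging method.

\begin{lemma}\label{doubling}
For all $n\ge0$ and $T\ge1$, we have
$$\ell(2T)-\ell(T)\le C\max\big\{(q_n/T)^{1/5},\ q_n^{-1/2}\big\}.$$
\end{lemma}

\proof Let $q=q_n$ and let $x$ be the maximum above, so that $q/T\le x^5$ and $q\ge x^{-2}$. The left-hand side is bounded, so we may assume that $x$ is smaller than any given constant. By proposition~\ref{almost}, on $D_{1-x}$ we can write
$$F_T(w)=\lambda we^{u(w)},\qquad u(w)=\sum_{m\ge1}u_mw^m,\qquad |u|\le\frac C{Tx}\le Cx^6.$$
Set
$$v(w)=\sum_{1\le m<q}\frac{u_m}{\lambda^m-1}w^m\qquad\text{and}\qquad u^*(w)=\sum_{m\ge q}u_mw^m,$$
so that $u(w)=v(\lambda w)-v(w)+u^*(w)$. We have $|\lambda^m-1|\ge2/q$ for $1\le m<q$, and $|u_mw^m|\le Ce^{-mx}/(Tx)$ on $D_{1-2x}$. On this disk, therefore,
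$$|v|\le\frac{Cq}{Tx^2}\le Cx^3,\qquad |wv'(w)|\le\frac{Cq}{Tx^3}\le Cx^2,\qquad |u^*|\le\frac{Ce^{-1/x}}{Tx^2}\le\frac{Cx}T.$$
Let $I(w)=\log|w|-\mathrm{Re}\,v(w)$. For $0<|w|\le1-3x$, we obtain
$$|I(F_T(w))-I(w)|\le|u^*(w)|+\big|v(\lambda we^{u(w)})-v(\lambda w)\big|\le\frac{Cx}T.$$
Thus, during the first $T$ steps and as long as an orbit stays in $D_{1-3x}$, the quantity $\log|w|$ increases by at most $C_1x$, for some constant $C_1$. The orbits starting in the disk of radius $(1-3x)e^{-C_1x}$ consequently remain in $D_{1-3x}$ for $T$ steps. We conclude with (\ref{stay}). \qed

\noindent{\bf Proof of proposition~\ref{gaps}.}
We must bound the sum of $\ell(2T)-\ell(T)$ over the integers $T=2^jT_i<S_{i+1}$, $j\ge0$. We group them according to the index $n$ for which $q_n^2\le T<q_{n+1}^2$. If $i\ge1$, then $n\ge n_i$, because $T_i\ge S_i\ge q_{n_i}^2$.

Fix $n$. The interval $\big[Q_n^{10},\lfloor q_{n+1}/Q_n^{10}\rfloor\big)$ is either empty or one of the intervals $[S_m,T_m)$. In both cases it contains none of our integers $T$. So at most $C\log Q_n$ members of the group satisfy $T<q_nq_{n+1}$. By lemma~\ref{doubling}, each of them contributes at most $Cq_n^{-1/5}$.

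The other members satisfy $q_nq_{n+1}\le T<q_{n+1}^2$. Lemma~\ref{doubling} with the index $n+1$ bounds their contributions by $C(q_{n+1}/T)^{1/5}$. This is a geometric series, with sum at most $Cq_n^{-1/5}$.

The whole group thus contributes at most $Cq_n^{-1/5}\log Q_n\le Cq_n^{-1/6}$. Summing over $n\ge n_i$, or over $n\ge0$ when $i=0$, gives at most $C\omega_i^2$. \qed

\section{Slow drift near a degenerate parabolic point.}\label{upper}

Here and in section~\ref{lower}, we fix a resonant index $n=n_i$ and abbreviate
$$p/q=p_n/q_n,\quad q'=q_{n+1},\quad Q=Q_n,\quad S=S_i,\quad T=T_i,\quad\Lambda=\Lambda_n,$$
as well as $\zeta=e^{2\pi ip/q}$ and $\delta_k=\delta_k(p/q,f)$. In these two sections the constants do not depend on $\kappa$. We take $\kappa$ so large that $Q\ge\kappa$ exceeds the finitely many constants which have to be absorbed.

We have $q'\ge Q^{20}$, $T\ge q'/(2Q^{10})$ and $|\lambda-\zeta|\le2\pi/q'$. So proposition~\ref{almost} gives, for $|w|\le1-1/Q$,
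\begin{equation}\label{near}
|F_S(w)-\zeta w|\le\frac{C}{Q^{9}}|w|,\qquad |F_T(w)-\zeta w|\le\frac{CQ^{11}}{q'}|w|\le\frac{C}{Q^{9}}|w|.
\end{equation}

Let us prove proposition~\ref{upperloss}. Put $x=1/Q$ and $F=F_S$. By (\ref{near}), the iterate $F^{\circ q}$ is defined on $D_{1-3x}$. We write
$$F^{\circ q}(w)=w+\sum_{m\ge0}b_mw^{m+1}.$$
Cauchy's estimate gives $|b_m|\le2(1-3x)^{-m-1}$. This is at most $C$ for $m\le dq$.

\begin{lemma}\label{coefficients}
We have $|b_m|\le CQ^4/q'$ for $m<q$. For $1\le k\le d-2$ and $m<(k+1)q$, we have $|b_m|\le CQ^{10}(\delta_k+1/q')$.
\end{lemma}

\proof Let $g\in\F$ satisfy $\|g-f\|\le2Q^{-10}$, and set $\tau=\|g-f\|+1/q'$. Let $w\in D_{1-2x}$ and $z=\phi_S(w)$. By the distortion estimates (\ref{koebe}),
$$|\zeta g(z)-P(z)|\le C\tau|z|\le C\tau r_S/x^2.$$
Since $|F(w)|\le1-x$, the same estimates and the one-quarter theorem show that for $t\le x$, the image under $\phi_S$ of the disk of radius $t$ around $F(w)$ contains the disk of radius $txr_S/32$ around $P(z)$. Hence $G=\psi_S\circ(\zeta g)\circ\phi_S$ is defined on $D_{1-2x}$, and
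$$|G-F|\le C\tau Q^3\le CQ^{-7}$$
there. On the same disk, $|F'|\le1+CQ^{-8}$ by (\ref{near}) and Cauchy's estimate. So the first $q$ iterates of a point of $D_{1-3x}$, under $F$ or under $G$, stay in $D_{1-2x}$, and
$$|G^{\circ q}-F^{\circ q}|\le C\tau Q^4\quad\text{on }D_{1-3x}.$$
If $g\in\Sigma_k(p/q)$, then $G^{\circ q}(w)=w+O(w^{(k+1)q+1})$. It follows that $|b_m|\le C\tau Q^4$ for $m<(k+1)q$.

The first assertion is the case $k=0$, $g=f$. The second one is trivial if $\delta_k\ge Q^{-10}$, because $|b_m|\le C$. Otherwise we choose $g\in\Sigma_k(p/q)$ with $\|g-f\|\le2\delta_k$. \qed

Define $s>0$ by $s^q=Q^{-10}e^{-\Lambda}$. Then $s\le e^{-10x}\le1-4x$. The definition of $\Lambda$ gives $\delta_k+1/q'\le2e^{k\Lambda}/q'$ for $1\le k\le d-1$. By lemma~\ref{coefficients}, we deduce that $|b_m|s^m\le C/q'$ for $kq\le m<(k+1)q$ and $1\le k\le d-2$. Since $\delta_{d-1}=1$, we also have
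$$\sum_{m\ge(d-1)q}|b_m|s^m\le\frac Cx\,s^{(d-1)q}\le\frac C{q'}.$$
Adding the terms with $m<q$, we find that $|F^{\circ q}(w)|\le(1+CQ^5/q')|w|$ on $D_s$. As $T\le q'/Q^{10}$, the iterate $F^{\circ qT}$ is defined on the disk of radius $se^{-C/Q^5}$. By (\ref{stay}),
$$\ell(T)-\ell(S)\le\ell(S+qT)-\ell(S)\le\frac{\Lambda+10\log Q}{q}+\frac C{Q^5}.$$
This proves proposition~\ref{upperloss}. \qed

\section{Surgery.}\label{surgery}

We now prove proposition~\ref{key}. Let $L\ge2$ be a bound for $|f'|$ on $D_R$, valid for all $f\in K$. Put $\zeta=e^{2\pi ip/q}$, $\|h\|=\sup|h|$ and $t=L^{dN}\|h\|$. We will show that $\delta_k(p/q,f)\le Cqt$. Since $\delta_k\le1$, we may assume that $qt$ is smaller than any given constant.

\step1 {\it A cut-off function.} The $d$ annuli $\{\rho\le|z|<\rho+5\}$, where $\rho=R/2+5j$ and $0\le j<d$, are disjoint and contained in $D_R$. Choose one which contains none of the points $P^{\circ N}(c_1),\dots,P^{\circ N}(c_{d-1})$, where the $c_j$ are the critical points of $P$. Let $\chi_0:\C\to[0,1]$ be smooth, equal to $1$ for $|z|\le\rho+2$ and to $0$ for $|z|\ge\rho+3$, with $|\nabla\chi_0|\le2$.

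Set $\chi=\chi_0\circ P^{\circ N}$ on $U_N$ and $\chi=0$ elsewhere. The map $P^{\circ N}:U_N\to D_R$ is proper, so $\chi$ is smooth with compact support in $U_N$. It is equal to $1$ near $0$, it satisfies $|\nabla\chi|\le2L^N$, and it is locally constant outside the compact set
$$Z=\big\{z\in U_N\ :\ \rho+2\le|P^{\circ N}(z)|\le\rho+3\big\}.$$

Let $z\in Z\cup\{0\}$. By the choice of $R$, we have $P^{\circ j}(z)\in D_{R/2}$ for $j<N$. By induction, $|z'-z|\le L^{-N}$ implies $|P^{\circ j}(z')-P^{\circ j}(z)|\le L^{j-N}$ for $j\le N$. So the disk of radius $L^{-N}$ around $z$ lies in $U_N$, and $|h'(z)|\le L^N\|h\|$. In particular,
$$|\zeta-\lambda|=|h'(0)|\le t.$$
If $z\in Z$, this disk is sent by $P^{\circ N}$ into the chosen annulus, so it contains no critical point. Hence $|P'|\ge cL^{-(d-1)N}$ on $Z$.

\step2 {\it A quasiregular map.} Let $\widetilde P=P+\chi h$. It is holomorphic outside $Z$, equal to $P+h$ near $0$ and equal to $P$ outside $D_R$. On $Z$,
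$$|\partial\widetilde P-P'|+|\bar\partial\widetilde P|\le CL^N\|h\|\le Ct\,|P'|.$$
Thus $\widetilde P$ is quasiregular, and its Beltrami coefficient has modulus at most $Ct$.

For $z\in Z$ and $j\le N$, an induction gives
$$|\widetilde P^{\circ j}(z)-P^{\circ j}(z)|\le(1+L+\dots+L^{j-1})\|h\|\le t\le1.$$
So $\widetilde P^{\circ j}(z)\in D_R$ for $j\le N$, and $|\widetilde P^{\circ N}(z)|\ge R/2$. It follows that $|\widetilde P^{\circ j}(z)|>R$ for all $j>N$. In other words, all the points of $Z$ leave $D_R$ at the same time $N+1$, and never return. Consequently, an orbit of $\widetilde P$ meets $Z$ at most once.

\step3 {\it Straightening.} On $\widetilde P^{-j}(Z)$, for $j\ge0$, let $\mu$ be the Beltrami coefficient of $\widetilde P^{\circ(j+1)}$. Let $\mu=0$ elsewhere. Then $\mu$ is invariant under $\widetilde P$, vanishes outside $D_R$, and satisfies $\|\mu\|_\infty\le Ct$. Let $\theta$ be the quasiconformal homeomorphism of $\C$ with coefficient $\mu$, normalized by $\theta(0)=0$ and $\theta(z)=z+O(1)$ at infinity. The $L^p$ estimate for the Beltrami equation \cite[chapter V]{A} gives $|\theta(z)-z|\le Ct$ on $\C$.

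The map $\widehat P=\theta\circ\widetilde P\circ\theta^{-1}$ is entire and asymptotic to $P$ at infinity. So it is a polynomial of degree $d$, and it fixes $0$. We have $|\widehat P-P|\le Ct$ on $\D$. Hence the coefficients of $\widehat P$ and $P$ differ by at most $Ct$.

The origin is an isolated fixed point of $\widehat P^{\circ q}$. The multiplicity of an isolated fixed point is its topological index, which is invariant under the conjugacy $\theta$. Therefore $\widehat P^{\circ q}(z)=z+O(z^{kq+2})$. In particular, $\widehat P'(0)$ is a $q$-th root of unity. It lies within $Ct<1/q$ of $\zeta$, so it is equal to $\zeta$. Thus $g=\widehat P/\zeta$ belongs to $\Sigma_k(p/q)$, and $\|g-f\|\le Ct$. \qed

\remark When $\Sigma_k(p/q)$ is empty, for instance when $k=d-1$, the argument shows that $qt$ cannot be small. This is what the proposition asserts in that case.

\section{The loss of radius at a resonance.}\label{lower}

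We prove proposition~\ref{lowerloss}, with the notation of section~\ref{upper}. Set
$$\Delta=\ell(T)-\ell(S)\qquad\text{and}\qquad x=\min\big\{1/10,\ \sqrt\eta+q^{-1/2}\big\}.$$
Note that $x\ge q^{-1/2}/10\ge1/Q$. Let $\Gamma$ be the circle $\{|w|=1-2x\}$ and let $\gamma=\phi_T(\Gamma)$. We first need to know that $\gamma$ does not come too close to $0$. The one-quarter theorem would lose a fixed factor at each resonance, which we cannot afford. We use instead the approximate symmetry of order $q$.

\begin{lemma}\label{round}
On $\gamma$ we have $\log|\psi_N|\ge-\Delta-E$, where $E=C(\eta+\sqrt\eta+q^{-1/2})$.
\end{lemma}

\proof The map $\iota=\psi_S\circ\phi_T$ is a univalent self-map of $\D$, with $\iota(0)=0$ and $\iota'(0)=e^{-\Delta}$. The mean of $v=\log|\iota|$ on $\Gamma$ is thus $\log(1-2x)-\Delta$. By (\ref{koebe}), on $D_{1-x}$ the gradient of $v$ with respect to $\log w$ is at most $2/x$.

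Let $w\in\Gamma$. Since $\iota\circ F_T=F_S\circ\iota$ and $|\iota(w)|\le|w|$, the first inequality of (\ref{near}) gives $|v(F_T(w))-v(w)|\le CQ^{-9}$. The second one gives $|v(F_T(w))-v(\zeta w)|\le CQ^{-8}$. So $v$ varies by at most $CQ^{-7}$ on the set $\{\zeta^jw\}$. These $q$ points are equally spaced on $\Gamma$. The oscillation of $v$ on $\Gamma$ is therefore at most $CQ^{-7}+C/(qx)\le Cx$, and
$$\log|\psi_S|\ge-\Delta-Cx\quad\text{on }\gamma.$$

Next, $\log|w/\psi_N(\phi_S(w))|$ is a nonnegative harmonic function on $\D$, equal to $\eta$ at $0$. By Harnack's inequality, for $|w|\le1-2x$ it is at most $\eta/x\le\sqrt\eta+10\eta$. This applies to the points of $\psi_S(\gamma)=\iota(\Gamma)$, and the lemma follows. \qed

Let $P_*(z)=\phi_T(\zeta\psi_T(z))$. This map is holomorphic on $U_T$, has multiplier $\zeta$ at $0$, and satisfies $P_*^{\circ q}=\mathrm{id}$. For $z=\phi_T(w)\in\gamma$, the estimates (\ref{near}) and (\ref{koebe}) give
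$$|P_*(z)-P(z)|=|\phi_T(\zeta w)-\phi_T(F_T(w))|\le\frac{2r_T}{x^3}\cdot\frac{CQ^{11}}{q'}\le\frac{CQ^{14}e^{-\Delta}}{q'},$$
because $r_T=r_Se^{-\Delta}\le Re^{-\Delta}$. Near $0$, write $P_*-P=\sum_{m\ge1}c_m\psi_N^m$. By the residue theorem in $U_T$,
$$c_m=\frac1{2\pi i}\int_\gamma\frac{P_*-P}{\psi_N^m}\,\frac{d\psi_N}{\psi_N}.$$
Applying (\ref{koebe}) to $\psi_N\circ\phi_T$, we see that $\int_\gamma|d\psi_N/\psi_N|\le4\pi/x$. With lemma~\ref{round}, we obtain
$$|c_m|\le\frac{CQ^{15}}{q'}\,e^{(m-1)\Delta+mE}.$$

Now fix $1\le k\le d-1$, and set
$$h=\sum_{m=1}^{kq+1}c_m\psi_N^m.$$
This function is holomorphic on the whole of $U_N$, where
$$|h|\le\frac{CQ^{16}}{q'}\,e^{kq\Delta+dqE}.$$
Moreover $P+h=P_*+O(z^{kq+2})$. So $P+h$ has multiplier $\zeta$ at $0$, and $(P+h)^{\circ q}(z)=z+O(z^{kq+2})$. Proposition~\ref{key} yields
$$\log^+(q'\delta_k)\le kq\Delta+C(qE+N+\log Q).$$
Dividing by $kq$ and taking the maximum over $k$ proves proposition~\ref{lowerloss}. The proof of theorem~\ref{main} is now complete. \qed

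\section{Typical polynomials.}

\noindent{\bf Proof of corollary~\ref{criterion}.}
Let $m_n$ be the minimum which appears in the statement. The term $k=1$ in the definition of $\Lambda_n$ is equal to $\log q_{n+1}-m_n$. The other terms are at most $\frac12\log q_{n+1}$. Hence $m_n/2\le\log q_{n+1}-\Lambda_n\le m_n$. By theorem~\ref{main}, for every Brjuno number $\alpha$,
$$\frac12\sum_{n\ge0}\frac{m_n}{q_n}-C\ \le\ B(\alpha)+\log r(\alpha,f)\ \le\ \sum_{n\ge0}\frac{m_n}{q_n}+C.$$
This proves the corollary. \qed

\noindent{\bf Proof of theorem~\ref{typical}.}
There are Brjuno numbers which have a given $p/q$ as an approximant, with the next denominator as large as we wish. By corollary~\ref{criterion}, $\mathcal E$ therefore contains every $\Sigma_1(p/q)$. Since $\Sigma_1(0/1)=\F\cap\{a_2=0\}$, the dimension of $\mathcal E$ is at least $2d-4$.

Conversely, let $V(p/q)$ be the set of $f\in\F$ with $\delta_1(p/q,f)<e^{-\sqrt q}$. Let $V$ be the set of $f$ which belong to $V(p/q)$ for infinitely many $p/q\in[0,1)$. If $f$ lies neither in $V$ nor in any $\Sigma_1(p/q)$, there is a constant $C(f)$ such that
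$$\log\frac1{\delta_1(p/q,f)}\le\sqrt q+C(f)\quad\text{for all }p/q.$$
By corollary~\ref{criterion}, $f\notin\mathcal E$. So it is enough to bound the dimensions of $V$ and of the sets $\Sigma_1(p/q)$.

The coefficient of $z^{q+1}$ in $P_{p/q,f}^{\circ q}$ is a polynomial $A_{p/q}$ in $(a_2,\dots,a_d)$, and $\Sigma_1(p/q)$ is the part of its zero set $H$ which lies in $\F$. Conjugation by $z\mapsto tz$ multiplies $a_j$ by $t^{j-1}$ and $A_{p/q}$ by $t^q$. So $A_{p/q}$ has degree at most $q$. It does not vanish at $(1,0,\dots,0)$, because a quadratic polynomial has only one cycle of petals. Thus $H$ is an algebraic hypersurface of degree at most $q$, of real dimension $2d-4$.

Fix $M>0$. The $(2d-4)$-dimensional volume of $H$ in the ball of radius $M+2$ around the origin is at most $C_Mq$, by Crofton's formula. Its volume in a ball of radius $\rho$ centered on $H$ is at least $c\rho^{2d-4}$, by Lelong's inequality (see \cite{Chi} for both facts). Take $\rho=e^{-\sqrt q}$ and a maximal $2\rho$-separated subset of $H\cap\{\|f\|\le M+1\}$. We see that $V(p/q)\cap\{\|f\|\le M\}$ is covered by at most $C_Mq\rho^{-(2d-4)}$ balls of radius $3\rho$. For every $\sigma>2d-4$, we have
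$$\sum_{q\ge1}q^2e^{-(\sigma-2d+4)\sqrt q}<\infty.$$
So the $\sigma$-dimensional Hausdorff measure of $V\cap\{\|f\|\le M\}$ is zero. Hence the dimension of $\mathcal E$ is at most $2d-4$. \qed

\appendix
\section{Arithmetic and distortion estimates.}\label{app}

For $\alpha=[\beta_0,\beta_1,\beta_2,\dots]$, the approximants are $p_n/q_n=[\beta_0,\dots,\beta_n]$. In particular $q_0=1$. We use the following standard properties:
$$\Big|\alpha-\frac{p_n}{q_n}\Big|<\frac1{q_nq_{n+1}},\qquad q_{n+2}\ge2q_n,\qquad \mathrm{dist}(m\alpha,\mathbb Z)\ge\frac1{2q_n}\ \text{ for }0<m<q_n.$$
By the second one, for each $\sigma>0$ we have $\sum_{n\ge m}q_n^{-\sigma}\le C_\sigma q_m^{-\sigma}$, where $C_\sigma$ does not depend on $\alpha$.

Let $\phi$ be univalent on $\D$ with $\phi(0)=0$, and let $|w|\le1-x$. Koebe's distortion theorems give
\begin{equation}\label{koebe}
|\phi(w)|\le\frac{|\phi'(0)|}{x^2},\qquad \frac x8\le\Big|\frac{\phi'(w)}{\phi'(0)}\Big|\le\frac2{x^3},\qquad \Big|\frac{w\phi'(w)}{\phi(w)}\Big|\le\frac2x.
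\end{equation}

\begin{thebibliography}{BCR}

\bibitem[A]{A} L. V. Ahlfors, {\it Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem[Br]{Br} A. D. Brjuno, {\it Analytical form of differential equations}, Trans. Moscow Math. Soc. 25 (1971) and 26 (1972).

\bibitem[BC1]{BC1} X. Buff and A. Ch\'eritat, {\it Upper bound for the size of quadratic Siegel disks}, Invent. Math. 156 (2004), 1--24. Preprint version: {\it On the size of quadratic Siegel disks: Part I}, arXiv:math/0305080.

\bibitem[BC2]{BC2} X. Buff and A. Ch\'eritat, {\it A new proof of a conjecture of Yoccoz}, Ann. Inst. Fourier 61 (2011), 319--350.

\bibitem[BCR]{BCR} X. Buff, A. Ch\'eritat and P. Roesch, {\it Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.

\bibitem[Ch]{Ch} A. Ch\'eritat, {\it On the size of Siegel disks with fixed multiplier for cubic polynomials}, arXiv preprint, 2020.

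\bibitem[Chi]{Chi} E. M. Chirka, {\it Complex analytic sets}, Kluwer, 1989.

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, {\it On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.

\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo and R. Zhang, {\it Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[M]{M} J. Milnor, {\it Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem[PM]{PM} R. P\'erez-Marco, {\it Total convergence or general divergence in small divisors}, Comm. Math. Phys. 223 (2001), 451--464.

\bibitem[R]{R} {\it Brjuno optimality and small cycles for rational maps and meromorphic functions of finite type}, preprint, arXiv:2612.29380.

\bibitem[Sh]{Sh} M. Shishikura, {\it On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 1--29.

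\bibitem[Si]{Si} C. L. Siegel, {\it Iteration of analytic functions}, Ann. of Math. 43 (1942), 607--612.

\bibitem[Y]{Y} J.-C. Yoccoz, {\it Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995), 3--88.

\end{thebibliography}

\end{document}
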